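\documentclass[12pt]{article}

\usepackage[UKenglish]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fancybox,parskip}
\allowdisplaybreaks

\def\eb{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\ri{\mathrm{i}}
\def\re{\mathrm{e}}
\def\DT{\partial_T}
\def\DX{\partial_X}
\def\Res{\operatorname{Res}}
\def\av{\operatorname{av}}
\def\Ree{\operatorname{Re}}
\def\Imm{\operatorname{Im}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\sA{\mathscr{A}}
\def\sB{\mathscr{B}}
\def\sM{\mathsf{M}}
\def\sC{\mathsf{C}}
\def\bn{\mathbf{n}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
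\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\textbf{\Large Validity of the Whitham modulation equations for}\\[2mm]
\textbf{\Large the elliptic wavetrains of the defocussing NLS equation}
\vspace{.6cm}

Claude. Autonomous unpublished manuscript
\vspace{.6cm}

\setlength{\fboxsep}{10pt}
\doublebox{\parbox{12.5cm}{
{\bf Abstract.}
The Whitham modulation equations are justified, in Sobolev spaces on the line,
for the elliptic (cnoidal) wavetrains of the defocussing nonlinear
Schr\"odinger equation as well as for its plane waves. Neither the wave nor
its modulation is assumed small, and the estimates hold on any compact time
interval on which the modulation is smooth and non-degenerate. The $n$th order
approximation has uniform error $O(\eb^{2n+1})$ for every $n\ge0$, and it is
stable, up to a phase shift, under perturbations whose size is independent of
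$\eb$. The proof rests on a conserved density which is pointwise non-negative
and vanishes only on the wavetrain.
}}
\end{center}

\section{Introduction}\label{sec-intro}

This paper is concerned with slowly modulated wavetrains of the defocussing
nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
\ri\partial_t\Psi+\partial_x^2\Psi-2|\Psi|^2\Psi=0\,,\qquad x\in\R,\ t\ge0\,.
\end{equation}
The factor $2$ can be removed by scaling $\Psi$. The non-zero travelling waves
with periodic modulus form two families,
\begin{equation}\label{wave}
\Psi(t,x)=U_0\big(p,\omega(p)t+k(p)x+\theta_0\big)\,,\qquad
p\in\cP_m\subset\R^{2m},\quad m=1,2\,,
\end{equation}
where $U_0(p,\cdot)$ is a function on $\T^m=(\R/2\pi\mathbb Z)^m$ and
$\omega,k\in\R^m$. For $m=1$ these are the plane waves. For $m=2$ they are the
\emph{elliptic wavetrains}, for which $|\Psi|^2$ is a non-constant elliptic
function. Both families are described in \S\ref{sec-wmes}.

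The theory of \textsc{Whitham}~\cite{w74} predicts that \eqref{nls} has
solutions close to
\begin{equation}\label{ansatz}
U_0\big(p(T,X),\eb^{-1}\Theta(T,X)\big)\,,\qquad T=\eb t,\quad X=\eb x,\quad
d\Theta=\omega(p)\,dT+k(p)\,dX\,,
\end{equation}
when $\eb\ll1$ and $p$ solves the \emph{Whitham modulation equations} (WMEs)
\begin{equation}\label{wme}
\DT\sA_0(p)+\DX\sB_0(p)=0\,.
\end{equation}
These $2m$ equations, written out in \eqref{AB1} and \eqref{AB2}, express
conservation of waves, of mean mass and, for $m=2$, of mean momentum. Our aim
is to prove this prediction for both families.

The case $m=1$ is well studied. \textsc{D\"ull \& Schneider}~\cite{ds09} proved
validity for analytic data, and \textsc{Bridges, Kostianko \&
Schneider}~\cite{bks20} extended this to plane waves of coupled NLS equations.
Our starting point is the theorem of \textsc{Bridges, Kostianko \&
Zelik}~\cite[Theorem 1.1]{bkz21}: for a modulated plane wave with data in
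$H^{3n+5}$, $n\ge1$, the $n$th order approximation has error $O(\eb^{2n})$ for
as long as the solution of the WMEs is smooth. Recently \textsc{Schneider \&
Thorin}~\cite{st26} obtained Sobolev estimates for the density and velocity,
in a framework covering several long-wave limits. The case $m=1$ is also the
semiclassical limit studied by \textsc{Grenier}~\cite{g98}, \textsc{Chiron \&
Rousset}~\cite{cr09} and \textsc{Alazard \& Carles}~\cite{ac09}. The last of
these already gives an $O(\eb)$ error, for short slow times, with data that do
not vanish at infinity. In all of these works the gauge symmetry reduces the
wavetrain to a constant, so that no averaging takes place.

Less is known when the profile really oscillates. The WMEs are known to govern
the spectrum, near the origin, of the linearisation about a fixed wave
(\textsc{Benzoni-Gavage, Noble \& Rodrigues}~\cite{bnr14}, \textsc{Clarke \&
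Marangell}~\cite{cm20}), and the linearised dynamics about cnoidal waves of the
Korteweg--de Vries (KdV) equation (\textsc{Rodrigues}~\cite{r18}). Inverse
scattering describes the modulated oscillations which emerge from particular
classes of non-oscillatory data (e.g.\ \textsc{Deift, Venakides \&
Zhou}~\cite{dvz97}, \textsc{Jin, Levermore \& McLaughlin}~\cite{jlm99}). We
know of no earlier result which attaches exact solutions of \eqref{nls} to an
arbitrary smooth solution of \eqref{wme} with $m=2$.

The work closest to our method is on the stability of a single, unmodulated,
wave. \textsc{Bottman, Deconinck \& Nivala}~\cite{bdn11} used squared
eigenfunctions of the Lax pair to show that elliptic wavetrains are local
minimisers of a higher-order conserved functional under subharmonic
perturbations, and \textsc{Gallay \& Pelinovsky}~\cite{gp15} gave a direct proof
for real profiles. \textsc{Bukieda \& de Rijk}~\cite{br26} recently used the
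analogous functional to prove that cnoidal waves of KdV are stable under
localised perturbations, up to a phase shift depending on $t$ and $x$. We take
the functional and the squared eigenfunctions from \cite{bdn11}, and our notion
of stability is that of \cite{br26}. The new step is to make the
\emph{density} of the functional pointwise non-negative and independent of the
phases, so that its parameters can follow a solution of \eqref{wme}.

The paper is organised as follows. The wavetrains and the WMEs are set out in
\S\ref{sec-wmes}, and the functional setting in \S\ref{sec-setup}. In
\S\ref{sec-approx} we construct correctors $U_j(T,X,\theta)$ and
$\Theta_j(T,X)$, which define the $n$th order approximation
\begin{equation}\label{hat}
\widehat\Psi=\widehat U\big(T,X,\eb^{-1}\widehat\Theta\big)\,,\qquad
\widehat U=U_0(p,\theta)+\sum_{j=1}^{2n+1}\eb^jU_j\,,\qquad
\widehat\Theta=\Theta+\sum_{j=1}^n\eb^{2j}\Theta_{2j}\,.
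\end{equation}
The positive density is constructed in \S\ref{sec-density}. It is used in
\S\ref{sec-exact} to prove the following theorem, and the plane wave case is
compared with \cite{bkz21} in \S\ref{sec-plane}. Norms are taken in the
original variable $x$, unless they carry a subscript $X$.

\begin{theorem}\label{main}
Let $m\in\{1,2\}$ and $n\ge0$. Let $p$ be a smooth solution of \eqref{wme} on
$[0,T_0]\times\R$, with values in a compact subset of $\cP_m$, such that
\begin{equation}\label{hyp}
\DX p\in C\big([0,T_0],H^s_X(\R)\big)\quad\mbox{for all } s\,.
\end{equation}
Then there are $\eb_0,\delta_0,C>0$ with the following property. If
$0<\eb\le\eb_0$ and
\[
\delta:=\|\Psi(0)-\widehat\Psi(0)\|_{H^m(\R)}\le\delta_0\,,
\]
then \eqref{nls} has a unique solution
$\Psi\in\widehat\Psi+C([0,T_0/\eb],H^m(\R))$ with this initial value. It can be
written as
$\Psi=\widehat U(T,X,\eb^{-1}\widehat\Theta+\psi)+W$, where
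$\psi(t,x)\in\R^m$ and
\begin{equation}\label{est1}
\|W(t)\|_{H^1}+\|\partial_x\psi(t)\|_{L^2}+\eb\|\psi(t)\|_{L^2}
\le C\big(\delta+\eb^{2n+3/2}\big)\,,\qquad 0\le t\le T_0/\eb\,.
\end{equation}
In particular,
\begin{equation}\label{est2}
\|\Psi(t)-\widehat\Psi(t)\|_{L^\infty}
\le C\big(\eb^{2n+1}+\eb^{-1/2}\delta\big)\,,\qquad 0\le t\le T_0/\eb\,.
\end{equation}
\end{theorem}

\begin{remark}
With $n=0$ and $\delta=0$, the theorem gives an exact solution which is
uniformly within $O(\eb)$ of Whitham's approximation \eqref{ansatz}, phases
included. If instead the initial value is \eqref{ansatz} itself, without the
corrector $\eb U_1$, then $\delta=O(\eb^{1/2})$. In this case \eqref{est1} shows
that $\Psi$ is uniformly within $O(\eb^{1/2})$ of
$U_0(p,\eb^{-1}\Theta+\psi)$, with $\psi$ bounded in $H^1_X$.
\end{remark}

\begin{remark}
No smallness of $T_0$ or of the variation of $p$ is required. The wavetrains
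at $X=\pm\infty$ may differ, and for $m=2$ the solution may have zeros. For
$m=1$ the theorem gains a power of $\eb$ over \cite{bkz21} and admits $n=0$.
Its main content, however, is the case $m=2$.
\end{remark}

\section{Wavetrains and their modulation equations}\label{sec-wmes}

We write $\ip ab=\Ree(\bar a\cdot b)$ for the real inner product on $\C$ or
$\C^2$, and $\av$ for the average over $\T^m$. A \emph{profile} is a smooth
function $U:\T^m\to\C$ with $\partial_{\theta_1}U=\ri U$, and its reflection is
$U^*(\theta)=\overline{U(-\theta)}$. The results of this section are
essentially classical. Proofs are included since the precise formulae are
needed later.

\subsection{The two families}

For $m=1$ we set $\cP_1=\{(k,A):A>0\}$, $U_0=A\re^{\ri\theta}$ and
$\omega=-k^2-2A^2$.

For $m=2$ we set
$\cP_2=\{(\kappa,\alpha_1,\alpha_2,\alpha_3):|\alpha_1|<\alpha_2<\alpha_3\}$ and
\[
\sigma=\alpha_1^2+\alpha_2^2+\alpha_3^2\,,\qquad J=\alpha_1\alpha_2\alpha_3\,,\qquad
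E=\alpha_1^2\alpha_2^2+\alpha_1^2\alpha_3^2+\alpha_2^2\alpha_3^2\,.
\]
Let $q(x)$ be the solution of
\begin{equation}\label{ode}
q''+\sigma q-2|q|^2q=0\,,\qquad q(0)=\alpha_1\,,\quad q'(0)=\ri\alpha_2\alpha_3\,,
\end{equation}
and put $\rho=|q|^2$. The first integrals
\[
J[q]=\ip{\ri q}{q'}\,,\qquad E[q]=|q'|^2+\sigma|q|^2-|q|^4
\]
take the values $J$ and $E$. Hence $(\rho')^2=4\prod_j(\rho-\alpha_j^2)$ and
$\rho''(0)>0$, so $\rho$ oscillates between $\alpha_1^2$ and $\alpha_2^2$ with
some minimal period $\ell$. The vector $(q,q')$ never vanishes, and
$\rho,\rho',J,E$ determine it up to a unimodular factor. Therefore
\begin{equation}\label{twist}
q(x+\ell)=\re^{\ri\chi}q(x)\,,
\end{equation}
where $\ell$ and $\chi$ are smooth on the convex set $\cP_2$. Define
\[
U_0=\re^{\ri(\theta_1-\chi\theta_2/2\pi)}q\Big(\frac{\ell\theta_2}{2\pi}\Big)\,,\qquad
k=\Big(\kappa+\frac\chi\ell,\frac{2\pi}\ell\Big)\,,\qquad
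\omega=-2\kappa k+(\kappa^2-\sigma,0)\,.
\]
Then $U_0(p,\omega t+kx)=\re^{\ri(\kappa x-\kappa^2t-\sigma t)}q(x-2\kappa t)$
solves \eqref{nls}, and $U_0^*=U_0$. The map
$\theta\mapsto(U_0,k\cdot\partial_\theta U_0)$ embeds $\T^2$ in $\C^2$, because
$(\rho,\rho')$ traces a simple closed regular curve.

\subsection{Two squared eigenfunctions}

The linearisations at $q$ of \eqref{ode} and of its first integrals are
\begin{gather*}
Lw=w''+(\sigma-2\rho)w-4\ip qw q\,,\\
\dot J(w)=\ip{\ri q}{w'}-\ip{\ri q'}{w}\,,\qquad
\dot E(w)=2\ip{q'}{w'}-2\ip{q''}{w}\,.
\end{gather*}
We have $L(\ri q)=Lq'=0$ and
\begin{equation}\label{wronsk}
\dot J(w)'=\ip{\ri q}{Lw}\,,\qquad \dot E(w)'=2\ip{q'}{Lw}\,.
\end{equation}
At each $x$, $\dot J$ and $\dot E$ are independent linear forms in
$(w,w')\in\C^2$. Their common kernel is spanned by $(\ri q,\ri q')$ and
$(q',q'')$. The polynomial
\[
R(\mu)=(\mu^2-\sigma)^2+8J\mu-4E
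\]
has the four roots $\mu_1<\mu_2<\mu_3<\mu_4$ given by
\[
\mu_{1,2}=-\alpha_3\mp(\alpha_2+\alpha_1)\,,\qquad
\mu_{3,4}=\alpha_3\mp(\alpha_2-\alpha_1)\,.
\]
The functions $w_\pm$ in the next lemma are squared eigenfunctions
(cf.\ \cite{bdn11}) at the midpoints of the two intervals on which $R<0$.

\begin{lemma}\label{lem-sq}
For either sign let $\mu=\pm\alpha_3$ and $\Omega=\pm\sqrt{-R(\mu)}$. There are
real $\ell$-periodic functions $\xi,\nu$ and a unimodular function $b$
satisfying \eqref{twist}, all smooth in $(p,x)$, such that, with
$g=\exp(2\int_0^x\xi)$ and $w=gb$,
\begin{gather}
b'=\ri\nu b\,,\quad (\nu')^2=-R(\nu)\,,\quad 2\xi'=2\rho+\nu^2-\sigma\,,\quad
\big((\mu-\nu)g\big)'=\Omega g\,,\label{sq1}\\
Lw=-\ri\Omega w\,,\qquad \dot J(w)=-\tfrac12\Omega g\,,\qquad
\dot E(w)=-\Omega\nu g\,,\label{sq2}\\
w''=(4\rho-\alpha_3^2)w+2g(q'+\ri\nu q)\,.\label{sq3}
\end{gather}
Indicating the sign by a subscript, the range of $\nu_+$ is $[\mu_1,\mu_2]$ and
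that of $\nu_-$ is $[\mu_3,\mu_4]$. In particular $\nu_+<\nu_-$, and
$\Omega/(\mu-\nu)>0$ for both signs.
\end{lemma}

\begin{proof}
Put $a=q'-\ri\mu q$, $D=2\rho+\mu^2-\sigma$ and $d=D-\ri\Omega\ne0$. The first
integrals give $4|a|^2=D^2-R(\mu)=|d|^2$. Define
\[
b=2a/d\,,\qquad q\bar b=\xi+\tfrac\ri2(\mu+\nu)\,.
\]
From $a'=Dq-\ri\mu a$ and $D'=4\ip qa=2D\xi-\Omega(\mu+\nu)$ we obtain
\[
b'/b=-\ri\mu+(2Dq\bar b-D')/d=\ri\nu\,.
\]
Since $q'\bar b=\frac12d+\ri\mu q\bar b$, it follows that
$(q\bar b)'=\frac12d+\ri(\mu-\nu)q\bar b$. The real part is the formula for
$\xi'$. The imaginary part is $\nu'=-\Omega+2(\mu-\nu)\xi$, which is the last
identity in \eqref{sq1}. Next, $J=\mu\rho+\frac12\Imm(d\bar qb)$ and
$\rho=\xi^2+\frac14(\mu+\nu)^2$ give
\[
(\mu-\nu)\xi^2-\Omega\xi
=2J+\tfrac12(\mu+\nu)(\mu^2-\sigma)-\tfrac14(\mu-\nu)(\mu+\nu)^2\,.
\]
Multiplying by $4(\mu-\nu)$ and adding $\Omega^2$, we find
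$(\nu')^2=\Omega^2+R(\mu)-R(\nu)=-R(\nu)$. The initial values in \eqref{ode}
give
\[
\nu_\pm(0)=\mp\alpha_3+\frac{\alpha_1}{\alpha_3}(\alpha_2\pm\alpha_1)\,,
\]
which lies in the interior of the stated interval. So $\nu$ is a non-constant
analytic solution of $(\nu')^2=-R(\nu)$, and it sweeps out that interval.

Finally, $w'=(2\xi+\ri\nu)w=-\ri\mu w+2gq$, and therefore
\[
w''=-\mu^2w+2ga+4\xi gq\,.
\]
Inserting $2ga=dw$ and $\xi g=\ip qw$ gives $Lw=-\ri\Omega w$. Inserting instead
$4\rho w=4\xi gq-2\ri(\mu+\nu)gq$ gives \eqref{sq3}. The expression for
$q'\bar b$ yields
\[
\dot J(w)=g\big(\mu\xi-\tfrac12\Omega\big)-\mu g\xi\,,\qquad
\dot E(w)=2g\big(\xi(D-\mu^2)-\tfrac12\nu\Omega\big)-2(2\rho-\sigma)g\xi\,,
\]
which completes \eqref{sq2}.
\end{proof}

\subsection{The modulation equations}

Let $U(T,X,\cdot)$ be a family of profiles and let $\omega,k$ be functions of
$(T,X)$ with $\DT k=\DX\omega$. Introduce the commuting derivations and the
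residual
\begin{equation}\label{res}
D_t=\omega\cdot\partial_\theta+\eb\DT\,,\quad D_x=k\cdot\partial_\theta+\eb\DX\,,\quad
\Res=\ri D_tU+D_x^2U-2|U|^2U\,,
\end{equation}
together with the vectors
\begin{align*}
\sA&=\big(k,\ \av|U|^2,\ \av\ip{\ri U}{D_xU}\big)\,,\\
\sB&=\big(-\omega,\ 2\av\ip{\ri U}{D_xU},\
\av(|D_xU|^2-|U|^4-\ip{\ri U}{D_tU})\big)\,.
\end{align*}
The last components, here and in \eqref{balance}, are omitted if $m=1$. The
product rule gives
\begin{equation}\label{balance}
\eb(\DT\sA+\DX\sB)=\big(0,\ 2\av\ip{\ri U}{\Res},\ 2\av\ip{D_xU}{\Res}\big)\,.
\end{equation}
The functions $\sA_0(p),\sB_0(p)$ in \eqref{wme} are the values of $\sA,\sB$ on
the wavetrain at $\eb=0$. For $m=1$ they are
\begin{equation}\label{AB1}
\sA_0=(k,A^2)\,,\qquad \sB_0=(k^2+2A^2,2kA^2)\,,
\end{equation}
and for $m=2$, with $M=\ell^{-1}\int_0^\ell\rho\,dx$,
\begin{equation}\label{AB2}
\sA_0=(k,\,M,\,J+\kappa M)\,,\qquad
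\sB_0=(-\omega,\,2J+2\kappa M,\,E+4\kappa J+2\kappa^2M)\,.
\end{equation}
The diagonal form for $m=2$ is due to \textsc{Forest \& Lee}~\cite{fl86} and
\textsc{Pavlov}~\cite{p87}.

\begin{proposition}\label{prop-hyp}
The Jacobian $\sA_0'(p)$ is invertible on $\cP_m$. There are linear coordinates
$\lambda_j$ on $\cP_m$ in which $(\sA_0')^{-1}\sB_0'$ is a real diagonal matrix.
\end{proposition}

\begin{proof}
For $m=1$ take $k\pm2A$; the speeds are $2k\pm2A$. For $m=2$ take
$\lambda_j=\mu_j-\kappa$ and put $\cD=\DT+2\kappa\DX$. Invertible row operations
turn the components of $\DT\sA_0+\DX\sB_0$ into
\begin{equation}\label{rows}
\begin{gathered}
\ell\cD\kappa+\cD\chi+\ell\DX\sigma\,,\qquad \cD\ell-2\ell\DX\kappa\,,\qquad
\cD(\ell M)+2\ell\DX J\,,\\
\ell\big(\cD J+M\cD\kappa+\DX E+4J\DX\kappa\big)\,.
\end{gathered}
\end{equation}
Fix $j$ and write $\partial_j=\partial/\partial\lambda_j$. Then
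$\partial_j\kappa=-\frac14$, $\partial_j\mu_i=\delta_{ij}-\frac14$ and
\[
\partial_j\sigma=\tfrac12\mu_j\,,\qquad
\partial_jJ=\tfrac18(\sigma-\mu_j^2)\,,\qquad
\partial_jE=J+\tfrac1{16}R'(\mu_j)\,.
\]
Let $\nu$ be the one of $\nu_\pm$ whose range avoids $\mu_j$, and let
$I_a=\int_0^\ell\nu^a\,dx$. By \eqref{sq1}, $I_0=\ell$, $I_1=\chi$ modulo $2\pi$,
and $I_2=\sigma\ell-2\ell M$. Moreover $I_a$ is a fixed multiple of
$\oint z^a(-R(z))^{-1/2}dz$, taken around the range of $\nu$. Differentiating
this contour integral with respect to the roots gives
\[
\partial_jI_a=\frac12\int_0^\ell\frac{\nu^a\,dx}{\nu-\mu_j}-\frac a4I_{a-1}\,.
\]
Thus $\ell_j:=\partial_j\ell\neq0$, and
\[
\partial_j\chi=\mu_j\ell_j+\tfrac14\ell\,,\qquad
\partial_j(\ell M)=\tfrac12(\sigma-\mu_j^2)\ell_j\,.
\]
Integrating the identity
$\big(\nu'/(\nu-\mu_j)\big)'=\frac12R'(\mu_j)/(\nu-\mu_j)-(\nu^2-\mu_j^2)$
over a period gives also $R'(\mu_j)\ell_j=\ell(\sigma-\mu_j^2-2M)$. Consequently
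the four expressions \eqref{rows} are equal to
\[
\sum_{j=1}^4c(\mu_j)\big(\ell_j\cD\lambda_j+\tfrac12\ell\DX\lambda_j\big)
\quad\mbox{with}\quad
c(\mu)=\mu,\ \ 1,\ \ \tfrac12(\sigma-\mu^2),\ \ \tfrac18R'(\mu)\,,
\]
respectively. These four polynomials are a basis of the cubics and the $\mu_j$
are distinct. The proposition follows, with speeds $2\kappa+\ell/(2\ell_j)$.
\end{proof}

\section{Validity theory: setting and strategy}\label{sec-setup}

By Proposition \ref{prop-hyp} the WMEs are symmetric hyperbolic. Hence initial
data with values in a compact subset of $\cP_m$, and with derivative in every
$H^s_X$, generate solutions as in Theorem \ref{main} for some $T_0>0$
(cf.\ \cite{m84}). From now on such a solution is fixed, and $T_0$ need not be
small.

Let $\cS$ be the space of smooth functions of $(T,X)$, or of $(T,X,\theta)$, all
of whose derivatives are continuous in $T\in[0,T_0]$ with values in $L^2$. It
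is an algebra, and it is stable under multiplication by smooth functions of
$(p,\theta)$. By \eqref{wme} and \eqref{hyp}, $\DX p$ and $\DT p$ belong to $\cS$.
Sobolev embedding on $\T^m$ gives
\begin{equation}\label{scale}
\Big\|\sup_\theta|F(T,\eb\,\cdot,\theta)|\Big\|_{L^2}\le C\eb^{-1/2}
\qquad\mbox{for } F\in\cS\,.
\end{equation}

We use three standard facts about \eqref{nls}. First, if a function is bounded
with all its derivatives and solves \eqref{nls} up to a residual in every $H^s$,
then the equation for its perturbations is locally well posed in $H^s$ for
integer $s\ge1$. The solution continues, with its initial regularity, while it
is bounded in $L^\infty$. This follows from Duhamel's formula and the product
estimate in $H^s\cap L^\infty$. Secondly, solutions of
$\ri\partial_tz+\partial_x^2z=F$ on $I\times\R$, $t_0\in I$, obey the Strichartz
estimate \cite{c03}
\begin{equation}\label{strich}
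\|z\|_{L^4(I,L^\infty)}\le C\big(\|z(t_0)\|_{L^2}+\|F\|_{L^1(I,L^2)}\big)\,.
\end{equation}
Thirdly, call a smooth function $h$ of $\Psi$ and finitely many of its
$x$-derivatives a \emph{conserved density} if $\partial_th=\partial_xf$ for
another such function $f$, identically once the time derivatives have been
eliminated by \eqref{nls}. The following are conserved densities, with gauge
invariant polynomial fluxes (see \cite{ft87,gp15}):
\begin{gather*}
h_0=|\Psi|^2\,,\qquad h_1=\ip{\ri\Psi}{\Psi_x}\,,\qquad h_2=|\Psi_x|^2+|\Psi|^4\,,\\
h_4=|\Psi_{xx}|^2+6|\Psi|^2|\Psi_x|^2+\big(\partial_x|\Psi|^2\big)^2+2|\Psi|^6\,.
\end{gather*}

The difficulty is that no energy controls the phase shift $\psi$ itself, but
only its gradient. Slow variation of the parameters could then be expected to
produce terms of size $\eb|\psi|^2$ in the energy balance, and these would be
fatal. We avoid them by measuring, at each point, the distance from
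$(\Psi,\dots,\partial_x^m\Psi)$ to the torus formed by \emph{all} phase shifts
of the approximate solution. The argument then resembles the relative entropy
method of \textsc{Dafermos}~\cite{d79}.

\section{Approximate solutions to all orders}\label{sec-approx}

The construction is a two-scale expansion of the type introduced by
\textsc{Luke}~\cite{l66}. Let $\mathcal L_p(\widetilde U,\widetilde\omega,\widetilde k)$
be the linearisation of $\Res|_{\eb=0}$ with respect to $(U,\omega,k)$ at the
wavetrain with parameter $p$.

\begin{lemma}\label{lem-cell}
Let $F$ be a profile such that
\begin{equation}\label{orth}
\av\ip{\partial_{\theta_j}U_0}{F}=0\,,\qquad 1\le j\le m\,.
\end{equation}
Then $\mathcal L_p(\widetilde U,\widetilde\omega,\widetilde k)=F$ has a solution
which depends linearly on $F$ and smoothly on $p$. It belongs to $\cS$ if
$p=p(T,X)$ and $F\in\cS$. If $F^*=\pm F$ then $\widetilde U^*=\pm\widetilde U$,
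and for the lower sign $\widetilde\omega=\widetilde k=0$.
\end{lemma}

\begin{proof}
If $m=1$ then $F=c\,\re^{\ri\theta}$ with $c$ real, and we take $(0,-c/A,0)$.

Let $m=2$. The map $F\mapsto F^\flat(x)=\re^{-\ri\kappa x}F(kx)$ identifies
profiles with functions satisfying \eqref{twist}. Take
$\widetilde\omega=-2\kappa\widetilde k$ and write
$z=(\widetilde k\cdot\partial_\theta U_0)^\flat$, which is an arbitrary element
of the real span of $\ri q$ and $q'$. The equation becomes
$L\widetilde U^\flat+2z'=F^\flat$, that is,
\[
L(\widetilde U^\flat+xz)=F^\flat\,.
\]
Solve $Lw=F^\flat$ with $w(0)=w'(0)=0$. By \eqref{wronsk} and \eqref{orth},
$\dot J(w)$ and $\dot E(w)$ vanish at $x=\ell$. So
$\re^{-\ri\chi}w(x+\ell)-w(x)$ is annihilated by $L$, $\dot J$ and $\dot E$, and
it equals $\ell z$ for a unique $z$ in the above span. Then
$\widetilde U^\flat=w-xz$ satisfies \eqref{twist}. Only a linear initial value
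problem over one period has been solved, which gives the regularity
statements. Reflection acts as $w\mapsto\overline{w(-x)}$, commutes with $L$ and
fixes $xz$. So $F^*=\pm F$ implies $w^*=\pm w$. For the lower sign
$2xz=-\widetilde U^\flat-(\widetilde U^\flat)^*$ is bounded, which forces $z=0$.
\end{proof}

\begin{proposition}\label{prop-approx}
There are profiles $U_j\in\cS$ and $\R^m$-valued functions $\Theta_j\in\cS$,
$j\ge1$, with $\Theta_j|_{T=0}=0$, $U_j^*=(-1)^jU_j$, and $\Theta_j=0$ for odd
$j$, such that the following holds for every $N\ge0$. Put
\[
U^N=U_0(p,\theta)+\sum_{j=1}^N\eb^jU_j\,,\qquad
\Theta^N=\Theta+\sum_{j=1}^N\eb^j\Theta_j\,.
\]
Then the residual \eqref{res} of $(U^N,\DT\Theta^N,\DX\Theta^N)$ is
$\eb^{N+1}$ times a polynomial in $\eb$ with coefficients in $\cS$.
\end{proposition}

\begin{proof}
In $\Res$, $\sA$ and $\sB$, the coefficients of positive powers of $\eb$ lie in
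$\cS$, since each of their terms contains a corrector or a derivative of $p$. We
argue by induction, adding the claim that the coefficient of $\eb^{N+1}$ in
$\Res$ satisfies \eqref{orth}. For $N=0$ this follows from \eqref{balance} and
\eqref{wme}, because $\ri U_0$ and $k\cdot\partial_\theta U_0$ span the same
space as the $\partial_{\theta_j}U_0$.

Assume the claims for $N-1$, and let $F$ be the coefficient of $\eb^N$ in the
residual. Solve $\mathcal L_p(\widetilde U,\widetilde\omega,\widetilde k)=-F$ by
Lemma \ref{lem-cell}, and add $\eb^N$ times
\[
(U_N,\omega_N,k_N)=(\widetilde U,\widetilde\omega,\widetilde k)
+\partial_p(U_0,\omega,k)\,p_N
\]
to the approximation. The second term is in the kernel of $\mathcal L_p$, so the
new residual is $O(\eb^{N+1})$ for any $p_N(T,X)$. The coefficients of $\eb^N$
in $\sA$ and $\sB$ are
\[
\sA_N=\sA_0'(p)p_N+\mathbf a\,,\qquad \sB_N=\sB_0'(p)p_N+\mathbf b\,,
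\]
with $\mathbf a,\mathbf b\in\cS$ independent of $p_N$. We require
\begin{equation}\label{linwme}
\DT\sA_N+\DX\sB_N=0\,,\qquad \sA_N|_{T=0}=0\,.
\end{equation}
By Proposition \ref{prop-hyp} this is a linear symmetric hyperbolic system for
$p_N$, whose coefficients are bounded with all derivatives. It has a unique
solution $p_N\in\cS$ on the whole of $[0,T_0]$. The first $m$ components of
\eqref{linwme} read $\DT k_N=\DX\omega_N$ and $k_N|_{T=0}=0$. Hence
$\Theta_N=\int_0^T\omega_N\,dT'$ satisfies $\DX\Theta_N=k_N$. Now
\eqref{balance} applies, and its terms of order $\eb^{N+1}$ give \eqref{orth}
for the new residual.

Reflection sends $\ri D_tU$ to $\ri D_tU^*$ and $D_xU$ to $-D_xU^*$, with $\eb$
replaced by $-\eb$ in both operators. So the induction hypothesis gives
$F^*=(-1)^NF$, and for even $N$ we get $U_N^*=U_N$. For odd $N$ we have
$\widetilde U^*=-\widetilde U$ and $\widetilde\omega=\widetilde k=0$. With
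$p_N=0$, the vectors $\sA$ and $\sB$ are then even in $\eb$. Thus
$\mathbf a=\mathbf b=0$, and $p_N=0$ is the solution of \eqref{linwme}.
\end{proof}

In this notation, \eqref{hat} is $\widehat U=U^{2n+1}$ and
$\widehat\Theta=\Theta^{2n+1}$.

\section{A positive conserved density}\label{sec-density}

In this section $p$ is constant. Write $y=(\Psi,\dots,\partial_x^{m-1}\Psi)\in\C^m$
and
\[
\mathbf y(p,\theta)=\big(U_0,\dots,(k\cdot\partial_\theta)^{m-1}U_0\big)\,,\qquad
\Gamma=\mathbf y(p,\T^m)\,.
\]

\begin{proposition}\label{prop-density}
For $p$ in a neighbourhood of a given compact subset of $\cP_m$, there are
constants $r,c>0$, real linear maps $\bn(p,\theta):\R^m\to\C^m$, and functions
$G(p,\theta,\eta)\in\C$ and $V(p,\theta,\eta)\in\R$, all smooth, with the
following properties.
\begin{enumerate}
\item The formula $y=\mathbf y(p,\theta)+\bn(p,\theta)\eta$ defines coordinates
$\theta\in\T^m$, $|\eta|\le r$ near $\Gamma$.
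\item $G(p,\theta,0)=0$ and $c|\eta|^2\le V\le c^{-1}|\eta|^2$.
\item In these coordinates,
\begin{equation}\label{density}
e=\big|\partial_x^m\Psi-(k\cdot\partial_\theta)^mU_0(p,\theta)-G(p,\theta,\eta)\big|^2
+V(p,\theta,\eta)
\end{equation}
is a conserved density, with a flux which is smooth in $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m=1$ write $\Psi=(A+\eta)\re^{\ri\theta}$ and take
\[
e=|\Psi_x-\ri k\Psi|^2+(|\Psi|^2-A^2)^2=h_2-2kh_1+(k^2-2A^2)h_0+A^4\,.
\]
Let $m=2$. By Galilean invariance, a gauge invariant conserved density remains
conserved when it is evaluated on $\re^{-\ri\kappa x}\Psi$. So it suffices to
construct a gauge invariant $e$ for $\kappa=0$. We subtract a total derivative
from a conserved density, following the classical method of fields of
extremals in the calculus of variations \cite{gh96}.

\emph{Step 1: a Lagrangian and four Jacobi fields.} Set
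\[
\Lambda=h_4-(\sigma+\alpha_3^2)h_2-4Jh_1+(\sigma\alpha_3^2-2E)h_0
=:|\Psi_{xx}|^2+\mathcal U(y)\,.
\]
For any function $\phi(x)$ put $\mathcal F=\phi''+\sigma\phi-2|\phi|^2\phi$. The
variational derivatives of $h_0,h_1,h_2$ with respect to $\bar\phi$ are $\phi$,
$-\ri\phi'$ and $\sigma\phi-\mathcal F$. That of $h_4$ is
\begin{multline*}
\phi''''+6|\phi'|^2\phi-6(|\phi|^2\phi')'-2(|\phi|^2)''\phi+6|\phi|^4\phi\\
=\mathcal F''-(4|\phi|^2+\sigma)\mathcal F-4\ri J[\phi]\phi'+(2E[\phi]+\sigma^2)\phi\,,
\end{multline*}
where we used $(|\phi|^2)'\phi'=2|\phi'|^2\phi+2\ri J[\phi]\phi'$. The
Euler--Lagrange equation of $\Lambda$ is therefore
\[
\mathcal F''-(4|\phi|^2-\alpha_3^2)\mathcal F-4\ri(J[\phi]-J)\phi'+2(E[\phi]-E)\phi=0\,.
\]
It is satisfied by $q$, and its linearisation at $q$ is
\begin{equation}\label{jacobi}
(Lw)''-(4\rho-\alpha_3^2)Lw-4\ri\dot J(w)q'+2\dot E(w)q=0\,.
\end{equation}
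Clearly $\ri q$ and $q'$ solve \eqref{jacobi}. By \eqref{sq2} and \eqref{sq3},
so do $w_+$ and $w_-$.

The vectors $(w,w')$ of these four solutions form a real basis of $\C^2$ at
\emph{every} $x$. Indeed, the first two span the kernel of $(\dot J,\dot E)$. On
the other two this map takes the values $-\Omega_\pm g_\pm(\frac12,\nu_\pm)$,
which are independent since $\nu_+<\nu_-$. Put
\[
\gamma_\pm=|\mu_\pm-\nu_\pm|\,g_\pm\,,\qquad
\beta_\pm=\frac{\Omega_\pm}{\mu_\pm-\nu_\pm}>0\,,\qquad
\bn_\pm=\gamma_\pm^{-1}(w_\pm,w_\pm')\,.
\]
By \eqref{sq1}, $\gamma_\pm'=\beta_\pm\gamma_\pm$. Hence $w_\pm$ and their
derivatives tend to zero as $x\to-\infty$. The vectors $\bn_\pm$ satisfy
\eqref{twist}, so they extend by gauge rotation to smooth functions on $\Gamma$.
Property 1 holds, for small $r$, with $\bn\eta=\eta_+\bn_++\eta_-\bn_-$.

\emph{Step 2: an approximate solution of the Hamilton--Jacobi equation.} Write
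$y=(y_0,y_1)$ and $P=(P_0,P_1)$. The Euler--Lagrange equation is equivalent to
\[
y'=H_P\,,\quad P'=-H_y\,,\qquad
H(y,P)=\ip{P_0}{y_1}+\tfrac14|P_1|^2-\mathcal U(y)\,,
\]
with $P_1=2\phi''$. The gauge rotations of $q$ fill an invariant torus
$(\mathbf y(\theta),\mathbf P(\theta))$, on which $H$ has a constant value $H_0$.

The four Jacobi fields lift to solutions of the linearised Hamiltonian system,
so their symplectic products are constant in $x$. The products involving
$w_\pm$ vanish, as is seen by letting $x\to-\infty$. The product of the lifts of
$\ri q$ and $q'$ vanishes because $H$ is gauge invariant. By Step 1, the four
lifts therefore span the graph of a \emph{symmetric} real $4\times4$ matrix
$\Sigma$. Translation by $\ell$ rotates this span by $\re^{\ri\chi}$, so $\Sigma$
extends to a smooth function on $\Gamma$. It satisfies
$d\mathbf P=\Sigma\,d\mathbf y$. Invariance of the graph is expressed by the
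Riccati equation
\begin{equation}\label{riccati}
\Sigma'+H_{yy}+H_{yP}\Sigma+\Sigma H_{Py}+\Sigma H_{PP}\Sigma=0\,.
\end{equation}

Since $\Sigma$ is symmetric, the form $\ip{\mathbf P}{d\mathbf y}$ is closed. Let
$S_0(\theta)$ be a local primitive, and set
\[
S=S_0+\ip{\mathbf P}{\bn\eta}+\tfrac12\ip{\Sigma\bn\eta}{\bn\eta}\,.
\]
The gradient of $S$ with respect to $y$ is single valued and gauge equivariant,
and
\[
\nabla S=\mathbf P+\Sigma\bn\eta+O(|\eta|^2)\,.
\]
So $\nabla S=\mathbf P$ and $\nabla^2S=\Sigma$ on $\Gamma$. On $\Gamma$, the
gradient of the function $H(y,\nabla S(y))$ is
$H_y+\Sigma H_P=-\mathbf P'+\Sigma\mathbf y'=0$. Its Hessian is the left-hand side
of \eqref{riccati}, because the derivative of $\nabla^2S$ in the direction $H_P$
is $\Sigma'$. Thus
\begin{equation}\label{hj}
H(y,\nabla S)=H_0+O(|\eta|^3)\,.
\end{equation}

\emph{Step 3: strict positivity.} The torus $\Gamma$ is invariant for
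$y'=H_P(y,\nabla S(y))$. The linearisation of this equation along $q$ has the
matrix $H_{Py}+H_{PP}\Sigma$, so it is solved by
$(w_\pm,w_\pm')=\gamma_\pm\bn_\pm$. In our coordinates the equation therefore
gives $\eta_\pm'=\beta_\pm\eta_\pm+O(|\eta|^2)$, whence
\begin{equation}\label{expand}
\ip{H_P(y,\nabla S)}{\nabla|\eta|^2}=2\beta_+\eta_+^2+2\beta_-\eta_-^2+O(|\eta|^3)\,.
\end{equation}
Let $S_\tau=S-\tau|\eta|^2$ and $e=\Lambda-\partial_x[S_\tau(y)]+H_0$. This is a
conserved density: the second term has the flux $-\partial_t[S_\tau(y)]$, and only
$\nabla S_\tau$ enters either expression. Completing the square,
\[
e=\big|\Psi_{xx}-\tfrac12\nabla_{y_1}S_\tau\big|^2+V\,,\qquad
V=H_0-H(y,\nabla S_\tau)\,.
\]
On $\Gamma$ we have
$\frac12\nabla_{y_1}S_\tau=\frac12\mathbf P_1=(k\cdot\partial_\theta)^2U_0$, so $e$
has the form \eqref{density} with $G(p,\theta,0)=0$. Since $H$ is quadratic in
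$P$, \eqref{hj} and \eqref{expand} give
\[
V=2\tau(\beta_+\eta_+^2+\beta_-\eta_-^2)
-\tfrac14\tau^2\big|\nabla_{y_1}|\eta|^2\big|^2+O(|\eta|^3)\,.
\]
Property 2 follows on choosing first $\tau>0$ and then $r$ small. Every object
above is smooth in $p$, so these choices can be made uniformly on compact sets.
\end{proof}

\section{Exact solutions near the modulated wavetrain}\label{sec-exact}

Fix $N\ge1$ and let $\Psi^N=U^N(T,X,\eb^{-1}\Theta^N)$. From now on $D_t$, $D_x$
and $\Res$ are those of $(U^N,\DT\Theta^N,\DX\Theta^N)$, and $\bn$, $G$, $V$ are
evaluated at $p=p(T,X)$.

\begin{theorem}\label{thm-stab}
If $\Delta:=\|\Psi(0)-\Psi^N(0)\|_{H^m}+\eb^{N-1/2}$ is sufficiently small, then
the solution $\Psi$ of \eqref{nls} exists on $[0,T_0/\eb]$, and
$\Psi=U^N(T,X,\eb^{-1}\Theta^N+\psi)+W$ with
\[
\|W\|_{H^1}+\|\partial_x\psi\|_{L^2}+\eb\|\psi\|_{L^2}\le C\Delta
\]
on this interval. The smallness threshold and $C$ do not depend on $\eb$.
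\end{theorem}

Until the end of the proof we assume that $\Psi(0)-\Psi^N(0)$ lies in every
$H^s$.

\subsection{The error equations}

Put $U^{(j)}=D_x^jU^N$, let $\bn_0,\dots,\bn_{m-1}$ be the components of $\bn$,
and define
\[
Y_j=U^{(j)}+\bn_j\eta\quad(0\le j<m)\,,\qquad Y_m=U^{(m)}+G\,,\qquad
Y=(Y_0,\dots,Y_{m-1})\,.
\]
The map $(\theta,\eta)\mapsto Y$ is $O(\eb)$-close in $C^1$ to the chart of
Proposition \ref{prop-density}. So for small $\eb$ it is a chart too, and its
Jacobian $\sM$ has a uniformly bounded inverse. While $y$ stays in the range of
this chart, define $\psi$, $\eta$ and $v$ by
\begin{equation}\label{coords}
y=Y(T,X,\theta,\eta)\,,\qquad \theta=\eb^{-1}\Theta^N+\psi\,,\qquad
\partial_x^m\Psi=Y_m+v\,.
\end{equation}
Here $\psi$ is the continuous lift to $\R^m$ which is small at $t=0$. By
continuity in $t$ it tends to zero as $|x|\to\infty$, and $\psi,\eta,v$ lie in
every $H^s$. Set
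\[
u=(\psi,\eta)\,,\qquad e=|v|^2+V\,,\qquad \cE(t)=\int_\R e\,dx\,.
\]
Then $\cE$ is comparable to $\|\eta\|_{L^2}^2+\|v\|_{L^2}^2$, and
\begin{equation}\label{initial}
\cE(0)^{1/2}+\|\psi(0)\|_{L^2}\le C\Delta\,.
\end{equation}

By a \emph{coefficient} we mean a function of $(\eb,T,X,\theta,\eta)$ which is
smooth up to $\eb=0$ and bounded with all its derivatives. We write
\begin{itemize}
\item $O(\eta)$ for a coefficient which vanishes at $\eta=0$;
\item $\cO_l$, $l=1,2$, for a polynomial in $v,\bar v$ of degree at most $l+1$,
with coefficients in this sense, which vanishes to order $l$ at $(\eta,v)=0$;
\item $\cR$ for a real linear expression in $D_x^j\Res$, $j\le m$, with such
coefficients.
\end{itemize}
By Taylor's formula, Proposition \ref{prop-approx} and \eqref{scale},
\begin{equation}\label{sizes}
|\cO_l|\le C(1+|v|)(|\eta|+|v|)^l\,,\qquad \|\cR\|_{L^2}\le C\eb^{N+1/2}\le C\eb\Delta\,.
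\end{equation}
For a coefficient $F$ write $F_u=(\partial_\theta F,\partial_\eta F)$. Along the
solution,
\[
\partial_x[F]=D_xF+F_u\partial_xu\,,\qquad \partial_t[F]=D_tF+F_u\partial_tu\,.
\]

Let $\iota:\C\to\C^m$ be the inclusion of the last component. Differentiating
$y=Y$ and using $Y_{j+1}-D_xY_j=O(\eta)$, we get
\begin{equation}\label{ux}
\partial_xu=\sM^{-1}\iota v+O(\eta)\,,\qquad\mbox{so that}\quad
\|\partial_x\psi\|_{L^2}+\|\eta\|_{H^1}\le C\cE^{1/2}\,.
\end{equation}
Let $\sC=(Y_m)_u\sM^{-1}\iota$, a real linear map of $\C$. Two differentiations
of the last equation in \eqref{coords} give
\begin{align*}
\partial_x^{m+1}\Psi&=U^{(m+1)}+v_x+\sC v+O(\eta)\,,\\
\partial_x^{m+2}\Psi&=U^{(m+2)}+v_{xx}+\sC v_x+\cO_1\,.
\end{align*}
For $j\le m$ we now subtract the identities
\begin{align*}
\partial_t\partial_x^j\Psi&=\ri\partial_x^{j+2}\Psi-2\ri\partial_x^j(|\Psi|^2\Psi)\,,\\
D_tU^{(j)}&=\ri U^{(j+2)}-2\ri D_x^j(|U^N|^2U^N)-\ri D_x^j\Res\,.
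\end{align*}
The cubic terms are the same polynomial, evaluated on
$(\partial_x^i\Psi)_{i\le m}$ and on $(U^{(i)})_{i\le m}$, so they differ by
$\cO_1$. The cases $j<m$ and $j=m$ give, respectively,
\begin{align}
\partial_tu&=\sM^{-1}\iota(\ri v_x)+\cO_1+\cR\,,\label{ut}\\
\partial_tv&=\ri v_{xx}+\mathsf Bv_x+\cO_1+\cR\,,\qquad
\mathsf B=\ri\sC-\sC\ri\,.\label{vt}
\end{align}
The map $\mathsf B$ anticommutes with $\ri$. It is thus a complex multiple of
conjugation, and so it is symmetric with respect to $\ip\cdot\cdot$. This is why
no derivative is lost below.

\subsection{The energy estimate}

\begin{lemma}\label{lem-energy}
While \eqref{coords} is defined,
\begin{equation}\label{energy}
\frac{d\cE}{dt}\le C\eb\big(1+\|v\|_{L^\infty}\big)\cE+C\eb\Delta\,\cE^{1/2}\,.
\end{equation}
\end{lemma}

\begin{proof}
Note that $V_u=O(\eta)$ and $D_tV=\cO_2$. By \eqref{ut} and \eqref{vt},
\[
\partial_te=2\ip v{\ri v_{xx}}+2\ip v{\mathsf Bv_x}+V_u\sM^{-1}\iota(\ri v_x)
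+\cO_2+\cR_1\,,
\]
where $\cR_1=2\ip v\cR+V_u\cR$. Put
\[
f_1=2\ip v{\ri v_x}+\ip v{\mathsf Bv}+V_u\sM^{-1}\iota(\ri v)\,.
\]
The symmetry of $\mathsf B$ and \eqref{ux} give
\begin{equation}\label{local}
\partial_te=\partial_xf_1+Q+\cR_1\,,\qquad Q=\cO_2\,.
\end{equation}

The function $Q$ is not small, but we claim that it is a total derivative up to
$\eb\cO_2$. It is built from $U^N,\bn,G,V$ by algebraic operations and by
$D_t,D_x,\partial_\theta,\partial_\eta$. At $\eb=0$ no slow derivative remains, so
\[
Q|_{\eb=0}=Q_0(p(T,X),\theta,\eta,v)\,,
\]
where $Q_0(p,\cdot)$ is the result of the same calculation for the unmodulated
wavetrain with parameter $p$. For that wavetrain $\cR_1=0$, and $e$ is the
conserved density \eqref{density}, with flux $f$ say. Hence
\[
Q_0=\partial_x[Z]\,,\qquad Z=f-f_1\,,
\]
identically in $\Psi$ and its $x$-derivatives.

Now $Q_0$ involves no derivative of $\Psi$ of order above $m$. Descending from
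the highest derivative in $Z$, we see that $Z$ involves none of order above
$m-1$. So $Z$ is a smooth function of $(p,y)$, or equivalently of
$(p,\theta,\eta)$. Insert $\Psi=U_0(p,kx+\theta_0)+s\phi(x)$, with
$\phi\in C_0^\infty(\R)$, in the identity. Since $Q_0=O(s^2)$, the function
$\ip{\nabla_yZ}{(\phi,\dots,\partial_x^{m-1}\phi)}$, evaluated at $s=0$, is
constant in $x$. It has compact support, so it is zero. As $\phi$ and $\theta_0$
are arbitrary, $\nabla_yZ=0$ on $\Gamma$. After subtracting a function of $p$, we
may assume that $Z$ vanishes to second order at $\eta=0$.

Return to the modulated problem, and evaluate $Z$ at $(p(T,X),\theta,\eta)$ with
$\theta,\eta$ given by \eqref{coords}. Then $\partial_x[Z]=D_xZ+Z_u\partial_xu$ is
of type $\cO_2$ by \eqref{ux}, and it equals $Q_0$ at $\eb=0$. By Taylor's
formula in $\eb$, $Q-\partial_x[Z]=\eb\cO_2$, as claimed. Thus
\[
\partial_te=\partial_x(f_1+Z)+\eb\cO_2+\cR_1\,.
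\]
Integration over $\R$ and \eqref{sizes} give \eqref{energy}.
\end{proof}

The norm $\|v\|_{L^\infty}$ is not controlled by $\cE$, but its time averages are.

\begin{lemma}\label{lem-strich}
Suppose that \eqref{coords} is defined and $\cE\le1$ on an interval
$I=[t_0,t_1]$ of length at most one. Then $\int_I\|v\|_{L^\infty}\,dt\le C$.
\end{lemma}

\begin{proof}
Let $\psi^\sharp(x)$ be the convolution of $\psi(t_0)$ with a fixed mollifier. By
\eqref{ux},
\[
\|\psi^\sharp-\psi(t_0)\|_{L^2}+\|\partial_x\psi^\sharp\|_{H^s}\le C_s\,.
\]
The function $\Psi^\sharp=U^N(T,X,\eb^{-1}\Theta^N+\psi^\sharp)$ is bounded with
all its $x$-derivatives. Its residual in \eqref{nls} is bounded in $H^m$, since
every term contains either $\Res$ or a derivative of $\psi^\sharp$. Let
$z=\Psi-\Psi^\sharp$. By \eqref{coords}, $\|z(t_0)\|_{H^m}\le C$, and $z$ is bounded
in $W^{m-1,\infty}$ on $I$. Consequently
\[
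\|\ri\partial_tz+\partial_x^2z\|_{H^m}\le C(1+\|z\|_{H^m})\quad\mbox{on } I\,.
\]
Gronwall's inequality bounds $z$ in $H^m$ on $I$, and then \eqref{strich} bounds
$\partial_x^mz$ in $L^4(I,L^\infty)$. Since $|v|\le C+|\partial_x^mz|$, the lemma
follows.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
Consider an interval $[0,t_*]\subset[0,T_0/\eb]$ on which the solution exists,
$\|\eta\|_{L^\infty}\le r/2$ and $\cE\le1$. Summing Lemma \ref{lem-strich} over
unit intervals gives
\begin{equation}\label{vint}
\eb\int_0^{t_*}\big(1+\|v\|_{L^\infty}\big)\,dt\le C\,.
\end{equation}
By \eqref{initial}, \eqref{energy} and Gronwall's inequality,
$\cE^{1/2}\le C\Delta$ on $[0,t_*]$. By \eqref{ux}, also
$\|\eta\|_{L^\infty}\le C\Delta$. The constants do not depend on $t_*$ or $\eb$.
For small $\Delta$ these bounds are stronger than those assumed, and $\Psi$ stays
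bounded. By continuation they hold on $[0,T_0/\eb]$. As $W=\bn_0\eta$, the
estimates for $W$ and $\partial_x\psi$ follow from \eqref{ux}.

To estimate $\psi$, use \eqref{ux} to write \eqref{ut} as
$\partial_tu=\partial_x[\sM^{-1}\iota(\ri v)]+\cO_1+\cR$. Multiplying the first $m$
components by $\psi$ and integrating by parts,
\[
\frac d{dt}\|\psi\|_{L^2}^2\le C\Delta^2
+C\big(1+\|v\|_{L^\infty}\big)\Delta\|\psi\|_{L^2}\,.
\]
By \eqref{initial} and \eqref{vint}, $K=\sup_t\|\psi\|_{L^2}$ satisfies
$K^2\le C\eb^{-1}(\Delta^2+\Delta K)$. Hence $\eb K\le C\Delta$.

Finally, approximate a general initial perturbation in $H^m$ by smooth ones. The
corresponding solutions are bounded uniformly in $L^\infty$. For fixed $\eb$ they
therefore converge in $\Psi^N+C([0,T_0/\eb],H^m)$, and the decomposition and the
estimates pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N=2n+2$, so that $U^N=\widehat U+\eb^NU_N$ and
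$\Theta^N=\widehat\Theta+\eb^N\Theta_N$. Since $\Theta_N|_{T=0}=0$, \eqref{scale}
gives $\|\Psi^N(0)-\widehat\Psi(0)\|_{H^m}\le C\eb^{N-1/2}$. So Theorem
\ref{thm-stab} applies with $\Delta\le C(\delta+\eb^{2n+3/2})$. Absorb
$\eb^{N-1}\Theta_N$ into $\psi$, and $\eb^NU_N(T,X,\theta)$ into $W$. By
\eqref{scale} this changes the left-hand side of \eqref{est1} by at most
$C\eb^{N-1/2}$, and \eqref{est1} is proved. Estimate \eqref{est2} follows from
$|\Psi-\widehat\Psi|\le C|\psi|+|W|$ and
$\|\psi\|_{L^\infty}^2\le\|\psi\|_{L^2}\|\partial_x\psi\|_{L^2}$.
\end{proof}

\section{Plane waves and the order of approximation}\label{sec-plane}

Let $m=1$. The construction of \S\ref{sec-approx} gives
$U_j=A_j(T,X)\re^{\ri\theta}$, where $A_j$ is real and vanishes for odd $j$. By
induction from \eqref{linwme}, $A_j|_{T=0}=0$ for all $j\ge1$. So every
approximation has the initial value \eqref{ansatz}, and the series \eqref{hat}
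are the expansions used in \cite{bkz21}, up to terms of order $\eb^{2n+2}$ in
$\widehat U$ and $\widehat\Theta$. In the norm of that paper we obtain the
following.

\begin{corollary}
Let $m=1$, $n\ge0$ and $\delta=0$ in Theorem \ref{main}. Then
\[
\big\|(\Psi-\widehat\Psi)\re^{-\ri\widehat\Theta/\eb}\big\|_{H^1_X}
\le C\eb^{2n+1}\,,\qquad T\le T_0\,.
\]
The exponent is optimal whenever $\Theta_{2n+2}\not\equiv0$. For $n=0$ this is so
whenever $A(0,\cdot)$ is not constant.
\end{corollary}

\begin{proof}
Write $\widehat U=\widehat A\re^{\ri\theta}$. The function to be estimated is
$\widehat A(\re^{\ri\psi}-1)+W\re^{-\ri\widehat\Theta/\eb}$, and
$\|F\|_{H^1_X}^2=\eb\|F\|_{L^2}^2+\eb^{-1}\|\partial_xF\|_{L^2}^2$. So the bound
follows from \eqref{est1}. Applying \eqref{est2} with $n+1$ to the same solution
gives
\[
\Psi-\widehat\Psi=\ri\eb^{2n+1}\Theta_{2n+2}\widehat\Psi+O(\eb^{2n+2})
\]
uniformly, which proves optimality. At $T=0$ the terms of order $\eb^2$ in the
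residual give $\DT\Theta_2=A^{-1}\DX^2A$. A bounded non-constant $A$ has
$\DX^2A\not\equiv0$.
\end{proof}

\begin{remark}
It is argued in \cite[\S7]{bkz21} that the order $\eb^{2n}$ cannot be improved,
because of a Jordan block at zero wavenumber. That block, however, amplifies
only the residual of the amplitude equation, which is the smaller of the two. For
$n\ge1$ the extra power is available even under the hypotheses of \cite{bkz21}.
In the notation of \S6 of that paper, put
$\|W\|_*=\|W\|_{H^1_X}+\eb^{-1}\|\Ree W\|_{L^2_X}$. Theorem 6.1 there bounds
$K=\sup_T\|W\|_*$ by a multiple of the same norm of the forcing
$\mathcal H(1+W)+\eb^{-1}F(W)$, where $F$ has only quadratic and cubic terms.
Theorem 5.2 there gives $\Ree\mathcal H=O(\eb^{2n+2})$ and
$\Imm\mathcal H=O(\eb^{2n+1})$ in $H^1_X$. Thus
\[
K\le C\big(\eb^{2n+1}+\eb^{2n}K+\eb^{-2}(K^2+K^3)\big)\,,
\]
and $K=O(\eb^{2n+1})$ by continuity in the length of the time interval.
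\end{remark}

\section{Concluding remarks}\label{sec-cr}

Theorem \ref{main} justifies Whitham's equations for both families of periodic
travelling waves of \eqref{nls}. Integrability enters through the density $h_4$
and the explicit formulae of \S\ref{sec-wmes}; inverse scattering is not used.
The stability argument of \S\ref{sec-exact} relies on it only through
Proposition \ref{prop-density}. In view of \cite{br26}, the cnoidal waves of KdV
are a natural next case.

For each $n$ the proof uses only finitely many derivatives of $p$, but we have
not counted them. A more substantial restriction is that $p$ stays in a compact
subset of $\cP_2$. This excludes the harmonic limit $|\alpha_1|\to\alpha_2$ and
the soliton limit $\alpha_2\to\alpha_3$, where the coordinates of
\S\ref{sec-density} degenerate. Both limits occur at the edges of a dispersive
shock wave, and estimates which are uniform up to these edges are not obtained
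here.

\end{document}
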